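# PFA implies that all isomorphisms between analytic quotients have continuous liftings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Proper Forcing Axiom implies that every isomorphism $\mathcal P(\mathbb N)/I\to\mathcal P(\mathbb N)/J$, for arbitrary analytic ideals $I$ and $J$, has a continuous lifting. This settles the set-theoretic half of Farah's rigidity conjecture. We deduce that isomorphisms between reduced products of matrix algebras, or of separable unital primitive C\*-algebras, over analytic ideals have Borel liftings. The main tool is a method for freezing gaps in analytic quotients of any complexity.

## 1. Introduction

All ideals on $\mathbb N$ are assumed to contain the ideal $\mathrm{Fin}$ of finite sets. A *lifting* of a map $\alpha:\mathcal P(\mathbb N)/I\to\mathcal P(\mathbb N)/J$ is a function $F:\mathcal P(\mathbb N)\to\mathcal P(\mathbb N)$ with $\alpha([x])=[F(x)]$ for all $x$.

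Farah [F3] conjectured that the Proper Forcing Axiom (PFA) implies that every isomorphism between quotients over Borel ideals lifts to a Boolean homomorphism. Farah and Shelah [FS] split this conjecture in two:

- **(RC1)** PFA implies that every such isomorphism has a continuous lifting.
- **(RC2)** An isomorphism with a continuous lifting lifts to a Boolean homomorphism.

The truth of (RC2) cannot be changed by forcing, so (RC1) carries the set-theoretic content. It is Problem 6.2(1) of [FS] and the forcing-axiom half of Conjecture 3.1 in the survey [FGVV].

**Previous results.** For $I=J=\mathrm{Fin}$, rigidity was proved consistent by Shelah [S]. It was derived from forcing axioms by Shelah–Steprāns [SS], Veličković [V], and De Bondt–Farah–Vignati [DFV]. Other ideals were treated by Just [J] and Farah [F1, F2].

The strongest such result is Farah's theorem [F4], which uses the Open Colouring Axiom (OCA) and Martin's Axiom for $\sigma$-linked posets. It gives continuous liftings when one of the two analytic ideals is "countably 80-determined by closed approximations". All such ideals are $F_{\sigma\delta}$. The theorem therefore does not cover, for example, automorphisms of the quotient over $\mathrm{Fin}\times\mathrm{Fin}$. Whether any forcing axiom reaches beyond this class is described in [F4] as "as open as ever".

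For arbitrary Borel ideals only consistency was known. Starting from a measurable cardinal, Farah and Shelah [FS] built a model in which all isomorphisms between Borel quotients have continuous liftings. Ghasemi [G] extended this to quotients of $\prod_n M_{k(n)}(\mathbb C)$. These models satisfy $\mathfrak d=\aleph_1$, so forcing axioms fail in them.

**New results.** We prove (RC1), for all analytic ideals.

**Theorem A** (PFA). *If $I$ and $J$ are analytic ideals, then every isomorphism $\mathcal P(\mathbb N)/I\to\mathcal P(\mathbb N)/J$ has a continuous lifting.*

Kanovei and Reeken [KR1, KR2] proved (RC2) when $J$ is $\mathrm{Fin}\times\mathrm{Fin}$, an ordinal ideal or a Weiss ideal. So Farah's full conjecture now holds for these ideals.

**Theorem B** (PFA). *Let $J$ be an analytic ideal and $\alpha:\mathcal P(\mathbb N)\to\mathcal P(\mathbb N)/J$ a Boolean homomorphism. Then the ideal of sets $a$ such that $\alpha\restriction\mathcal P(a)$ has a continuous lifting is nonmeager.*

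For C\*-algebras $A_n$, let $\bigoplus_I A_n$ consist of the bounded sequences $(x_n)$ such that $\{n:\|x_n\|\ge\varepsilon\}\in I$ for all $\varepsilon>0$.

**Theorem C** (PFA). *Let $I,J$ be analytic ideals and let $A_n,B_n$ be separable unital primitive C\*-algebras, for instance matrix algebras. Every isomorphism*
$$\prod_n A_n\Big/\bigoplus_I A_n\longrightarrow \prod_n B_n\Big/\bigoplus_J B_n$$
*has a Borel lifting between the products of the unit balls.*

Theorem C follows from a lifting theorem for reduced products of Polish metric spaces (Theorem 8.2). For $I=J=\mathrm{Fin}$ that theorem is due, in a sharper form, to De Bondt and Vignati [DV].

The main tool is a theorem of ZFC. Its Boolean case reads as follows. A set $c$ *separates* families $\mathcal A_0,\mathcal A_1$ modulo $J$ if $a\setminus c\in J$ for all $a\in\mathcal A_0$ and $b\cap c\in J$ for all $b\in\mathcal A_1$.

**Theorem D.** *Let $J$ be an analytic ideal, and suppose $a\cap b\in J$ for all $a\in\mathcal A_0$ and $b\in\mathcal A_1$. Suppose that $\mathcal A_0\cup\mathcal A_1$ generates a nonmeager ideal and that no set separates $\mathcal A_0,\mathcal A_1$ modulo $J$. Then a proper forcing adds subfamilies of size at most $\aleph_1$ that cannot be separated modulo $J$ in any further $\omega_1$-preserving extension.*

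We do not prove (RC2), and we do not decide whether OCA and Martin's Axiom suffice for Theorem A.

**Method.** The plan of filling a gap while freezing its image comes from [SS]. Earlier freezing arguments use open colourings defined from closed approximations to the ideal. We instead take Baire-generic limits of countably complete filters. A forcing with elementary submodels as side conditions, in the style of Todorcevic [To], imposes a version of Hausdorff's gap condition. This makes every analytic superset of the frozen family contain such a generic limit (§§3–4).

PFA then shows that certain gaps are filled in the Silver and Cohen extensions, and the lifting is read off the names (§§5–7). That last step adapts ideas of [FS] and [G].

## 2. Preliminaries

We count $\mathcal P(\mathbb N)$ as an ideal, except when forming quotients. The quantifier $\forall^*$ means "for comeager many".

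We use the following results from [K]: Lusin separation, the Kuratowski–Ulam theorem, Novikov's theorem that $\forall^*$ preserves analyticity, Jankov–von Neumann uniformization, and Borel uniformization of Borel sets with comeager sections. We also use two standard facts ([Ta], [F1, §3.10]).

- **(T1)** If $C$ is comeager in a countable product of finite sets, there are disjoint finite sets of coordinates $L_j$ and assignments $v_j$ on $L_j$ such that every point extending infinitely many $v_j$ lies in $C$.
- **(T2)** An ideal is nonmeager if and only if, for each partition of $\mathbb N$ into finite intervals, it contains a union of infinitely many of them. In that case the same holds for every sequence of disjoint finite sets.

Analytic sets and Borel functions are reinterpreted in forcing extensions using fixed codes.

Call an ideal $\mathcal C$ **thick** if no Borel set includes $\mathcal C$ and is disjoint from $\mathcal C^*=\{\mathbb N\setminus c:c\in\mathcal C\}$.

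**Lemma 2.1.** *Nonmeager ideals are thick. An analytic ideal that includes a thick ideal contains $\mathbb N$.*

*Proof.* A nonmeager ideal and its dual are invariant under finite changes. So every Borel superset of either is comeager, and two such sets meet. For the second claim, a proper analytic ideal is separated from its dual by a Borel set, by Lusin's theorem. ∎

**Lemma 2.2** (standard). *Let $\alpha:\mathcal P(\mathbb N)\to\mathcal P(\mathbb N)/J$ be a homomorphism and $a\subseteq\mathbb N$. Suppose $\Gamma\subseteq\mathcal P(a)\times\mathcal P(\mathbb N)$ is analytic and each section $\Gamma_x$ is a nonempty subset of $\alpha(x)$. Then $\alpha\restriction\mathcal P(a)$ has a continuous lifting.*

*Proof.* We may assume $a$ is infinite. Jankov–von Neumann uniformization gives a lifting $h$ whose restriction to some comeager set $C$ is continuous. By (T1) there are a partition $a=a_0\sqcup a_1$ and sets $t_i\subseteq a_i$ such that $(x\cap a_i)\cup t_{1-i}\in C$ for all $x$ and $i$. The required lifting is
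$$x\mapsto\bigcup_{i<2}\big(h((x\cap a_i)\cup t_{1-i})\cap h(a_i)\big).\qquad∎$$

PFA is used only through the following standard reflection principle (compare [CS]).

**Lemma 2.3** (PFA). *Let $R$ be a set of reals, $e$ a real and $\psi$ a $\Sigma_1$ formula. Suppose a proper forcing adds a sequence $\rho$ of length $\omega_1$, with terms in the ground-model set $R$, such that $\psi(\rho,e,\omega_1)$ holds. Then such a sequence exists in $V$.*

*Proof.* Take a name for a transitive set $M$ of size $\aleph_1$ that contains $\rho,e,\omega_1$ and satisfies $\psi(\rho,e,\omega_1)$. Take also a name for a bijective enumeration $(m_\xi)_{\xi<\omega_1}$ of $M$. Choose a filter meeting $\aleph_1$ dense sets that decide:

- each first-order statement about finitely many $m_\xi$ in $(M,\in)$, together with the index of a witness for each true existential statement;
- the rank of each $m_\xi$;
- the indices of $\rho$, of $e$ and of each ordinal $\le\omega_1$;
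- each value $\rho(\xi)\in R$.

These decisions define an extensional structure on $\omega_1$, and the ranks show that it is well-founded. Its transitive collapse satisfies $\psi(\rho',e,\omega_1)$ for a sequence $\rho'$ from $R$. Finally, $\Sigma_1$ formulas are upward absolute. ∎

## 3. A freezing dichotomy for analytic sets

This section and the next are in ZFC. Fix a countable set $\Lambda$. For a finite sequence $\sigma$, write $[\sigma]$ for the set of its infinite extensions.

### Certificates

**Definition 3.1.** Let $(z_\gamma)_{\gamma<\omega_1}$ be points of $\Lambda^\omega$ and let $(B_\beta)_{\beta<\omega_1}$ be analytic subsets of $\Lambda^\omega$. A *certificate* for them consists of:

- a continuous increasing chain of countable sets $T_\beta=\{p_{\beta,n}:n\in\omega\}$, for $\beta<\omega_1$;
- a sequence $\sigma_p\in\Lambda^{<\omega}$ for each $p\in\bigcup_\beta T_\beta$;
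- for each $p\in T_\beta$, sets $A(p,\beta)\subseteq[\beta,\omega_1)$ and $D(p,\beta)\subseteq T_\beta$, where $\sigma_q$ properly extends $\sigma_p$ for all $q\in D(p,\beta)$.

These must satisfy three conditions.

- **(C1)** The sets $A(p,\beta)$ are nonempty and decrease as $\beta$ increases. If $\gamma\in A(p,\beta)$, then $z_\gamma\in[\sigma_p]$.
- **(C2)** For each $\gamma$ and $n$, all but finitely many $\beta<\gamma$ have this property: if $\gamma\in A(p_{\beta,n},\beta)$, then $\gamma\in A(q,\beta)$ for some $q\in D(p_{\beta,n},\beta)$.
- **(C3)** If $q_0=p_{\beta,0}$ and $q_{k+1}\in D(q_k,\beta)$ for all $k$, then $\bigcup_k\sigma_{q_k}\notin B_\beta$.

For each $\beta$, (C3) is a $\mathbf\Pi^1_1$ assertion about countable objects, so it is witnessed by a rank function. Hence the existence of a certificate is $\Sigma_1$ in $\omega_1$, the sequence of points and the sequence of codes.

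**Lemma 3.2.** *If there is a certificate for $(z_\gamma)$ and $(B_\beta)$, then no analytic set $Z$ satisfies $\{z_\gamma:\gamma<\omega_1\}\subseteq Z\subseteq\bigcap_\beta B_\beta$.*

*Proof.* Suppose that $Z$ contains all $z_\gamma$. Write $Z=\varphi[\omega^\omega]$ with $\varphi$ continuous, and choose $w_\gamma$ with $\varphi(w_\gamma)=z_\gamma$.

For $\tau\in\omega^{<\omega}$, call $(p,\tau)$ *alive* if for every $\beta$ with $p\in T_\beta$ there is $\gamma\in A(p,\beta)$ with $w_\gamma\in[\tau]$. By (C1), every pair $(p,\emptyset)$ is alive. If $(p,\tau)$ is alive, so is some $(p,\tau^\frown i)$, because the sets $A(p,\beta)$ decrease and $\omega_1$ is regular.

For an alive pair $(p,\tau)$, let $\mathrm{Bad}(p,\tau,n)$ be the set of $\beta$ such that $p_{\beta,n}=p$ and there are no $q\in D(p,\beta)$ and $\gamma\in A(q,\beta)$ with $w_\gamma\in[\tau]$.

This set is finite. Otherwise take distinct $\beta_0,\beta_1,\dots$ in it, an ordinal $\delta$ above them all, and $\gamma\in A(p,\delta)$ with $w_\gamma\in[\tau]$. Then $\gamma\in A(p,\beta_i)$ for all $i$, which contradicts (C2).

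By continuity of the chain there is a limit ordinal $\beta$ such that, for all $p\in T_\beta$ and all $\tau$:

1. if $(p,\tau)$ is alive, then $\mathrm{Bad}(p,\tau,n)\subseteq\beta$ for all $n$;
2. if $(p,\tau)$ is not alive, then an ordinal below $\beta$ witnesses this.

Suppose $p\in T_\beta$ and $(p,\tau)$ is alive. By (1) there are $q\in D(p,\beta)$ and $\gamma\in A(q,\beta)$ with $w_\gamma\in[\tau]$. By (2), $(q,\tau)$ is alive.

We can therefore build alive pairs $(q_k,\tau_k)$ with $q_0=p_{\beta,0}$, $q_{k+1}\in D(q_k,\beta)$ and $\tau_k\subsetneq\tau_{k+1}$. Choose $\gamma_k\in A(q_k,\beta)$ with $w_{\gamma_k}\in[\tau_k]$. Then
$$\bigcup_k\sigma_{q_k}=\lim_k z_{\gamma_k}=\varphi\Big(\bigcup_k\tau_k\Big)\in Z.$$
By (C3), this point is not in $B_\beta$. ∎

### Generic limits of $\sigma$-filters

A *$\sigma$-filter* on a set is a proper filter closed under countable intersections. Two $\sigma$-filters are *compatible* if every member of one meets every member of the other; they then generate a $\sigma$-filter. Given a countable partition of the set, every $\sigma$-filter extends to one that contains a piece of the partition.

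Fix a nonempty set $X\subseteq\Lambda^\omega$. Let $T$ be the tree of finite sequences $p=(\mathcal U_1\subseteq\dots\subseteq\mathcal U_k)$ of $\sigma$-filters on $X$ such that each $\mathcal U_i$ contains $X\cap[\sigma_i]$ for some $\sigma_i\in\Lambda^i$. Put $\mathcal U_p=\mathcal U_k$ and $\sigma_p=\sigma_k$. For the empty sequence, put $\mathcal U_\emptyset=\{X\}$ and $\sigma_\emptyset=\emptyset$.

Let $\kappa=(2^{2^{\mathfrak c}})^+$, and let $\mathcal K$ be the set of countable $K\prec H(\kappa)$ with $X,\Lambda\in K$. For $K\in\mathcal K$, the tree $T_K=T\cap K$ is countable and has no terminal nodes. Its branch space $[T_K]$ is Polish, and the map
$$\lim:[T_K]\to\Lambda^\omega,\qquad \lim(u)=\bigcup_k\sigma_{u\restriction k},$$
is continuous. For a $\sigma$-filter $\mathcal U\in K$, put $\mathcal U[K]=\bigcap(\mathcal U\cap K)$. Note that $\mathcal U[K]\in\mathcal U$.

Call $O\subseteq X$ **$K$-dense** if every $\sigma$-filter on $X$ that belongs to $K$ extends to a $\sigma$-filter $\mathcal V\in K$ with $O\in\mathcal V$. The set $O$ need not belong to $K$. Finite intersections of $K$-dense sets are $K$-dense.

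**Lemma 3.3.** *Suppose $\mathcal S\subseteq\mathcal K$, $\bigcup\mathcal S=H(\kappa)$, and $O(K)$ is $K$-dense for each $K\in\mathcal S$. Then for every $m\geq1$, countably many of the sets $O(K)^m$ cover $X^m$.*

*Proof.* Otherwise their complements generate a $\sigma$-filter $\mathcal W$ on $X^m$. Choose $K\in\mathcal S$ with $\mathcal W\in K$.

The image of $\mathcal W$ under the first projection is a $\sigma$-filter in $K$. Extend it to some $\mathcal V\in K$ containing $O(K)$. Then $\mathcal W$ and the pullback of $\mathcal V$ are compatible, so they generate a $\sigma$-filter in $K$.

Repeat this for the other coordinates. The resulting $\sigma$-filter contains both $O(K)^m$ and its complement, a contradiction. ∎

**Theorem 3.4.** *Let $\mathcal B$ be any family of analytic subsets of $\Lambda^\omega$. At least one of the following holds.*

- **(a)** *There is $K\in\mathcal K$ such that $\lim^{-1}(B)$ is comeager in $[T_K]$ for every $B\in\mathcal B$.*
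- **(b)** *A proper forcing adds sequences $(z_\gamma)_{\gamma<\omega_1}$ from $X$ and $(B_\beta)_{\beta<\omega_1}$ from $\mathcal B$, together with a certificate for them.*

*Proof.* Assume (a) fails. For each $K\in\mathcal K$, the Baire property gives $B_K\in\mathcal B$, a node $p_K\in T_K$ and decreasing dense open sets $W_i^K\subseteq[T_K]$ such that
$$[p_K]\cap\bigcap_iW_i^K\cap{\lim}^{-1}(B_K)=\emptyset.\tag{1}$$
Enumerate $T_K=\{p_{K,n}:n\in\omega\}$ with $p_{K,0}=p_K$. Let $D_K(p)$ be the set of proper extensions $q\in T_K$ of $p$ with $[q]\subseteq W^K_{|p|}$. Writing $p=p_{K,n}$, define
$$O_n(K)=\big(X\setminus\mathcal U_p[K]\big)\cup\bigcup_{q\in D_K(p)}\mathcal U_q[K].$$

Each $O_n(K)$ is $K$-dense. To see this, let $\mathcal U\in K$ be a $\sigma$-filter. If $\mathcal U$ is incompatible with $\mathcal U_p$, then by elementarity it contains the complement of a member of $\mathcal U_p\cap K$. So it contains $O_n(K)$. Otherwise there is a node $p^\frown\mathcal V\in T_K$ with $\mathcal V\supseteq\mathcal U$. Extend this node to some $q\in D_K(p)$. Then $\mathcal U_q\in K$ extends $\mathcal U$ and contains $O_n(K)$.

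*The forcing.* Let $\theta=|H(\kappa)|^+$. A *model* is a countable $N\prec H(\theta)$ that contains $X$, $\Lambda$, $H(\kappa)$ and the function $(n,K)\mapsto O_n(K)$. Its *trace* $N\cap H(\kappa)$ belongs to $\mathcal K$.

A condition of $\mathbb P$ is a finite sequence of triples $(N,z,f)$, where $N$ is a model, $z\in X$ and $f\subseteq T$ is finite. Each triple must belong to the model of the next triple. Put $Q\le P$ if, for every triple $(N,z,f)$ of $P$:

- $Q$ has a triple $(N,z,f')$ with $f'\supseteq f$;
- $z\in O_n(N'\cap H(\kappa))$ whenever $n<|P|$ and $N'\in N$ is a model occurring in $Q$ but not in $P$.

This relation is transitive. Adding a triple on top of a condition places no restriction on its point $z$.

*Properness.* Let $M$ be a countable elementary submodel of a sufficiently large $H(\chi)$ containing all these objects, and let $P\in\mathbb P\cap M$. Put $N^1=M\cap H(\theta)$, and obtain $P^+$ by adding a triple with model $N^1$ on top of $P$. We show that $P^+$ is $M$-generic.

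Let $\mathcal D\in M$ be dense open, and let $R\le P^+$ belong to $\mathcal D$. Let $R_0\in M$ be the part of $R$ below $N^1$. Let the remaining triples have models $N^1\in\dots\in N^m$, traces $K^1,\dots,K^m$ and points $z^1,\dots,z^m$.

Consider the conditions in $\mathcal D$ obtained by adding $m$ triples on top of $R_0$. Let $\mathcal T_m\subseteq\mathcal K^m$ be the set of sequences of traces of these $m$ triples. For $j<m$ define, by downward recursion,
$$\mathcal T_j=\Big\{t\in\mathcal K^j:\ \bigcup\{K:t^\frown K\in\mathcal T_{j+1}\}=H(\kappa)\Big\}.$$
All the $\mathcal T_j$ belong to $N^1$.

We claim that $(K^1,\dots,K^j)\in\mathcal T_j$ for each $j\le m$. This is clear for $j=m$. If it holds for $j+1$, then the set $\{K:(K^1,\dots,K^j,K)\in\mathcal T_{j+1}\}$ belongs to $N^{j+1}$ and contains the trace of $N^{j+1}$. By elementarity its union is $H(\kappa)$, which proves the claim for $j$. In particular $\emptyset\in\mathcal T_0$.

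Put $O(K)=\bigcap_{n<|R|}O_n(K)$. Given $t\in\mathcal T_j\cap N^1$ with $j<m$, apply Lemma 3.3 to $\{K:t^\frown K\in\mathcal T_{j+1}\}$. By elementarity the countable subfamily can be chosen in $N^1$, and it is then a subset of $N^1$. So there is $K\in N^1$ with $t^\frown K\in\mathcal T_{j+1}$ and $z^1,\dots,z^m\in O(K)$.

After $m$ such steps we have $(\bar K^1,\dots,\bar K^m)\in\mathcal T_m\cap M$ with $z^i\in O(\bar K^j)$ for all $i,j$. Choose $Q\in\mathcal D\cap M$ witnessing that this sequence is in $\mathcal T_m$. Then $Q$ followed by the top $m$ triples of $R$ is a common extension of $Q$ and $R$. Hence $\mathbb P$ is proper.

*The certificate.* Let $G\subseteq\mathbb P$ be generic. The models occurring in $G$ form an $\in$-chain, and by density their union is $H(\theta)^V$. Each has countably many predecessors and $\omega_1$ is preserved, so the chain has type $\omega_1$. Enumerate it as $(N_\beta)$, with points $z_\beta$ and traces $K_\beta$. Put $T_\beta=T_{K_\beta}$.

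The chain $(T_\beta)$ is continuous. Indeed, let $\beta$ be a limit ordinal and $p\in T_\beta$. Below a condition containing $N_0$ and $N_\beta$, it is dense to have $p$ in the finite set attached to the immediate predecessor of $N_\beta$. If $N_\eta$ is that predecessor in such a condition from $G$, then $p\in T_{\eta+1}$ and $\eta+1<\beta$.

Set $B_\beta=B_{K_\beta}$, $p_{\beta,n}=p_{K_\beta,n}$, $D(p,\beta)=D_{K_\beta}(p)$ and
$$A(p,\beta)=\{\gamma\ge\beta:z_\gamma\in\mathcal U_p[K_\beta]\}.$$
These sets are nonempty by density, since a new top point can be chosen in $\mathcal U_p[K_\beta]$. The rest of (C1) is immediate.

For (C2), choose $P\in G$ containing $N_\gamma$ with $|P|>n$. Then $z_\gamma\in O_n(K_\beta)$ for every $\beta<\gamma$ such that $N_\beta$ does not occur in $P$. Finally, (C3) follows from (1) and $\mathbf\Pi^1_1$ absoluteness. ∎

## 4. Freezing coherent families

**Definition 4.1.** An *analytic sheaf* is an uncountable Polish space $S$ with an analytic ternary relation $s=_at$, for $s,t\in S$ and $a\subseteq\mathbb N$, such that:

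1. each $=_a$ is an equivalence relation;
2. for all $s,t$, the set $\{a:s=_at\}$ is an ideal;
3. there is a Borel map $(s,t,a)\mapsto s|_at$ with $s|_at=_as$ and $s|_at=_{\mathbb N\setminus a}t$.

With the map in (3) fixed, these axioms are $\mathbf\Pi^1_2$. By Shoenfield's theorem they hold in forcing extensions.

The basic example is the *Boolean sheaf* of an analytic ideal $J$. Here $S=\mathcal P(\mathbb N)$, and $s=_at$ means $(s\mathbin\triangle t)\cap a\in J$.

A family $\mathcal F\subseteq\mathcal P(\mathbb N)\times S$ is *coherent* if $s=_{a\cap b}t$ for all $(a,s),(b,t)\in\mathcal F$. A *uniformization* of $\mathcal F$ is an $r\in S$ with $r=_as$ for all $(a,s)\in\mathcal F$. Let $\operatorname{dom}\mathcal F$ be the ideal generated by the first coordinates of members of $\mathcal F$.

Let $\mathcal F^+$ consist of the pairs $(b,t)$ for which there are finitely many $(a_i,s_i)\in\mathcal F$ such that $b\setminus\bigcup_i a_i$ is finite and $t=_{a_i}s_i$ for all $i$. Then $\mathcal F$ and $\mathcal F^+$ have the same uniformizations. If $\mathcal F$ is coherent, axiom (3) shows that the first coordinates of $\mathcal F^+$ are exactly the members of $\operatorname{dom}\mathcal F$.

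Using a Borel isomorphism $S\cong\omega^\omega$, identify $\mathcal P(\mathbb N)\times S$ with $\Lambda^\omega$, where $\Lambda=2\times\omega$. For $y=(b,t)$, define the analytic set
$$B(y)=\{(a,s):s=_{a\cap b}t\}.$$
An *obstruction in $\mathcal F$* consists of sequences $(z_\gamma)$ and $(y_\beta)$ from $\mathcal F^+$ and a certificate for $(z_\gamma)$ and $(B(y_\beta))$.

**Lemma 4.2.** *A family with an obstruction has no uniformization.*

*Proof.* If $r$ is a uniformization, the analytic set $\{(a,s):s=_ar\}$ contains every $z_\gamma$ and is included in every $B(y_\beta)$. This contradicts Lemma 3.2. ∎

**Theorem 4.3.** *Let $\mathcal F$ be a coherent family with $\operatorname{dom}\mathcal F$ thick. Either $\mathcal F$ has a uniformization, or a proper forcing adds an obstruction in $\mathcal F$.*

*Proof.* Apply Theorem 3.4 to $X=\mathcal F^+$ and $\mathcal B=\{B(y):y\in X\}$. Alternative (b) gives an obstruction, so suppose $K$ witnesses (a). We will glue two generic limits that have complementary domains.

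Define $\pi_0(a,s)=a$ and $\pi_1(a,s)=\mathbb N\setminus a$ on $X$. For a $\sigma$-filter $\mathcal U$ on $X$, let
$$\operatorname{tr}_i(\mathcal U)=\{C\subseteq\mathcal P(\mathbb N)\text{ Borel}:\pi_i^{-1}(C)\in\mathcal U\}.$$
Call a pair of $\sigma$-filters $(\mathcal U_0,\mathcal U_1)$ *matched* if $\operatorname{tr}_0(\mathcal U_0)=\operatorname{tr}_1(\mathcal U_1)$.

*Claim 1. A matched pair exists.*

Let $\mathcal N$ consist of the sets $C_0\cup C_1$, where each $C_i$ is Borel and disjoint from $\pi_i[X]$. This is a $\sigma$-ideal of Borel sets, and thickness says that $\mathcal P(\mathbb N)\notin\mathcal N$. Let $\mathcal U_i$ be generated by the complements of the sets $\pi_i^{-1}(C)$, for $C\in\mathcal N$.

If $C'$ is Borel and $\pi_i^{-1}(C')\subseteq\pi_i^{-1}(C)$ with $C\in\mathcal N$, then $C'\setminus C$ misses $\pi_i[X]$, so $C'\in\mathcal N$. Thus each $\mathcal U_i$ is proper, and $\operatorname{tr}_i(\mathcal U_i)$ is the filter dual to $\mathcal N$.

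*Claim 2. If $(\mathcal U_0,\mathcal U_1)$ is matched and $\mathcal V_0\supseteq\mathcal U_0$ is a $\sigma$-filter, then $(\mathcal V_0,\mathcal V_1)$ is matched for some $\mathcal V_1\supseteq\mathcal U_1$. The same holds with the indices exchanged.*

Generate $\mathcal V_1$ from $\mathcal U_1$ and the sets $\pi_1^{-1}(C)$, for $C\in\operatorname{tr}_0(\mathcal V_0)$. Suppose $C'$ is Borel and $\pi_1^{-1}(C')\in\mathcal V_1$. Then for some $C\in\operatorname{tr}_0(\mathcal V_0)$,
$$C'\cup(\mathcal P(\mathbb N)\setminus C)\in\operatorname{tr}_1(\mathcal U_1)\subseteq\operatorname{tr}_0(\mathcal V_0).$$
Hence $C'\in\operatorname{tr}_0(\mathcal V_0)$. So $\mathcal V_1$ is proper and the pair is matched.

Both claims hold in $K$ by elementarity. A *position* is a tuple $(p_0,p_1,\mathcal V_0,\mathcal V_1)\in K$ such that $p_i\in T$, $\mathcal U_{p_i}\subseteq\mathcal V_i$, and $(\mathcal V_0,\mathcal V_1)$ is matched. Let $\Omega$ be the Polish space of infinite sequences of positions in which the filters increase and both nodes are properly extended at each step. Taking unions of nodes gives continuous maps $\zeta_0,\zeta_1:\Omega\to[T_K]$.

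Given a position, $i<2$ and a dense open $W\subseteq[T_K]$, we can proceed as follows. Append to $p_i$ a $\sigma$-filter in $K$ extending $\mathcal V_i$. Extend the resulting node to some $q$ with $[q]\subseteq W$. Replace $p_i$ by $q$ and $\mathcal V_i$ by $\mathcal U_q$, and restore matching by Claim 2.

Doing this for both values of $i$ produces a next position. Hence $\Omega$ is nonempty, and the $\zeta_i$-preimage of every comeager set is comeager.

Write $\lim\zeta_i(u)=(a_i(u),s_i(u))$. Matching, applied to the sets $\{c:n\in c\}$, gives $a_1(u)=\mathbb N\setminus a_0(u)$. Define the Borel map
$$r(u)=s_0(u)|_{a_0(u)}s_1(u).$$
For each $(b,t)\in X$, alternative (a) says that both limits lie in $B(b,t)$ for comeager many $u$. Therefore
$$\forall^*u\quad r(u)=_bt.\tag{2}$$
So the analytic ideal $\{b:\forall^*(u,u')\ r(u)=_br(u')\}$ includes $\operatorname{dom}\mathcal F$. By Lemma 2.1 it contains $\mathbb N$. By Kuratowski–Ulam there is $u_0$ such that $r(u_0)=_{\mathbb N}r(u)$ for comeager many $u$. By (2), $r(u_0)$ uniformizes $\mathcal F$. ∎

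**Proof of Theorem D.** In the Boolean sheaf of $J$, apply Theorem 4.3 to
$$\{(a,\mathbb N):a\in\mathcal A_0\}\cup\{(b,\emptyset):b\in\mathcal A_1\}.$$
An obstruction involves at most $\aleph_1$ members of this family, and it remains an obstruction while $\omega_1$ is preserved. Now apply Lemma 4.2. ∎

## 5. Applying PFA

Let $S$ be an analytic sheaf, $E$ a Polish space, and $\mathcal A$ any family of analytic subsets of $E\times\mathcal P(\mathbb N)\times S$. For $x\in E$ put
$$\mathcal F_x=\{(c,s):(x,c,s)\in A\text{ for some }A\in\mathcal A\}.$$
In a forcing extension, $\mathcal F_x$ is defined from the reinterpretations of the members of the ground-model family $\mathcal A$.

**Proposition 5.1** (PFA). *Suppose $\mathcal F_x$ has a uniformization for every $x\in E$. Then in every proper forcing extension, $\mathcal F_x$ has a uniformization for every $x\in E$ such that $\operatorname{dom}\mathcal F_x$ is thick.*

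*Proof.* In $V$ every $\mathcal F_x$ is coherent. For each pair of members of $\mathcal A$ this is a $\mathbf\Pi^1_2$ statement, so every $\mathcal F_x$ is coherent in the extension too.

Suppose the conclusion fails. By Theorem 4.3, a two-step iteration of proper forcings adds a sequence $(A_\xi)_{\xi<\omega_1}$ from $\mathcal A$ with the following property: for some $x\in E$, the union of the sections $(A_\xi)_x$ has an obstruction.

This property is $\Sigma_1$ in the sequence of codes, $\omega_1$ and a real parameter. By Lemma 2.3 such a sequence exists in $V$. By Lemma 4.2 some $\mathcal F_x$ in $V$ has no uniformization, a contradiction. ∎

Recall that Cohen forcing keeps ground-model nonmeager sets nonmeager, and that every Cohen name for a real is given by a Borel function of the generic.

**Corollary 5.2** (PFA). *Let $E$ be $2^\omega$ or $\omega^\omega$, and let $\Phi:E\to S$ be any function. Let $\mathcal H$ be a family of Borel maps $c:E\to\mathcal P(\mathbb N)$ such that each set $\{(x,s):s=_{c(x)}\Phi(x)\}$ is analytic. Suppose Cohen forcing on $E$ forces that $\{c(\dot x):c\in\mathcal H\}$ generates a nonmeager ideal. Then there is a Borel $g:E\to S$ such that, for each $c\in\mathcal H$,*
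$$\forall^*x\quad g(x)=_{c(x)}\Phi(x).$$

*Proof.* Let $\mathcal A$ consist of the sets $A_c=\{(x,c(x),s):s=_{c(x)}\Phi(x)\}$. In $V$, $\Phi(x)$ uniformizes $\mathcal F_x$. By Shoenfield's theorem, all sections $(A_c)_x$ are nonempty in the Cohen extension.

Proposition 5.1 therefore gives a Borel $g$ such that $g(\dot x)$ is forced to uniformize $\mathcal F_{\dot x}$. The analytic set
$$\{x:\exists s\ \big((x,c(x),s)\in A_c\text{ and }g(x)=_{c(x)}s\big)\}$$
is forced to contain $\dot x$, so it is comeager. ∎

## 6. The local step

Let $E=\prod_nX_n$, where each $X_n$ is finite and has at least two elements. *Silver forcing* on $E$ consists of the partial functions $p$ with $p(n)\in X_n$ and co-infinite domain, ordered by extension. Write $[p]$ for the set of total extensions of $p$, and $\dot x$ for the generic point.

This forcing is proper and has continuous reading of names: given a name for an element of $\omega^\omega$, densely many $p$ force it to equal $g(\dot x)$ for some continuous $g:[p]\to\omega^\omega$. Both facts follow by the usual fusion argument; see [Gr] and [G, §3].

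**Lemma 6.1.** *Let $p$ be a condition, let $b\cup\operatorname{dom}p$ be co-infinite, and let $A\subseteq E$ be analytic or coanalytic. If every $q\le p$ with $b\subseteq\operatorname{dom}q$ forces $\dot x\in A$, then $A$ is comeager in $[p]$.*

*Proof.* Otherwise the complement of $A$ is comeager in $[p']$ for some finite extension $p'$ of $p$. Apply (T1) in $[p']$ to obtain assignments $v_j$ on finite sets $L_j$. Choose an infinite $d\subseteq\mathbb N\setminus(b\cup\operatorname{dom}p')$ that misses infinitely many $L_j$.

Let $q\le p'$ have domain $\mathbb N\setminus d$ and extend every $v_j$ with $L_j\cap d=\emptyset$. Then $[q]\cap A=\emptyset$. By absoluteness $q$ forces $\dot x\notin A$, a contradiction. ∎

For a function $\Phi:E\to S$ into an analytic sheaf, define
$$\Gamma_c(\Phi)=\{(x,s):s=_c\Phi(x)\},\qquad \mathcal J(\Phi)=\{c:\Gamma_c(\Phi)\text{ is analytic}\}.$$
The family $\mathcal J(\Phi)$ is an ideal. Indeed, $\Gamma_c=E\times S$ for finite $c$, and $\Gamma_{b\cup c}=\Gamma_b\cap\Gamma_c$. For $b\subseteq c$, we have $(x,s)\in\Gamma_b$ exactly when $s=_bt$ for some $t$ with $(x,t)\in\Gamma_c$.

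**Proposition 6.2** (PFA). *Suppose $\Phi:E\to S$ and $F:\mathcal P(\mathbb N)\to\mathcal P(\mathbb N)$ satisfy $F(\mathbb N\setminus a)=\mathbb N\setminus F(a)$ and*
$$x\restriction a=y\restriction a\ \Longrightarrow\ \Phi(x)=_{F(a)}\Phi(y).$$
*Then for every partition of $\mathbb N$ into finite intervals, some union $a$ of infinitely many of them has $F(a)\in\mathcal J(\Phi)$.*

*Proof.* Merging the coordinates in each interval preserves the hypotheses. So it is enough to find an infinite $a$ with $F(a)\in\mathcal J(\Phi)$.

Let $\mathcal A$ consist of the closed sets
$$[x\restriction a]\times\{F(a)\}\times\{\Phi(x)\}\qquad(x\in E,\ a\subseteq\mathbb N).$$
For each $y\in E$, the element $\Phi(y)$ uniformizes $\mathcal F_y$.

*Claim. Silver forcing forces that $\mathcal C=\operatorname{dom}\mathcal F_{\dot x}$ is thick.*

Suppose not. Let $U\subseteq\omega^\omega\times\mathcal P(\mathbb N)$ be the standard universal analytic set. By continuous reading, there are a condition $p$ and continuous maps $g_0,g_1:[p]\to\omega^\omega$ such that $p$ forces
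$$\mathcal C\subseteq U_{g_0(\dot x)},\qquad \mathcal C^*\subseteq U_{g_1(\dot x)},\qquad U_{g_0(\dot x)}\cap U_{g_1(\dot x)}=\emptyset.$$
Choose $b$ that splits $\mathbb N\setminus\operatorname{dom}p$ into two infinite sets. Every $q\le p$ whose domain includes $b$ forces $F(b)\in\mathcal C$. Every $q\le p$ whose domain includes $\mathbb N\setminus b$ forces $F(b)\in\mathcal C^*$.

Apply Lemma 6.1 three times. For comeager many $x\in[p]$, the sets $U_{g_0(x)}$ and $U_{g_1(x)}$ are disjoint and both contain $F(b)$. This contradiction proves the claim.

By Proposition 5.1 and continuous reading, there are a condition $p$ and a Borel map $g:[p]\to S$ such that $p$ forces $g(\dot x)$ to uniformize $\mathcal F_{\dot x}$. Split $\mathbb N\setminus\operatorname{dom}p$ into infinite sets $a$ and $a'$.

For each $x\in E$, the condition $p\cup(x\restriction a)$ forces $g(\dot x)=_{F(a)}\Phi(x)$. By Lemma 6.1,
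$$\forall^*y\in\prod_{n\in a'}X_n\qquad g\big(p\cup(x\restriction a)\cup y\big)=_{F(a)}\Phi(x).$$
Consequently $s=_{F(a)}\Phi(x)$ if and only if $\forall^*y\ \ g(p\cup(x\restriction a)\cup y)=_{F(a)}s$. This condition is analytic in $(x,s)$, so $F(a)\in\mathcal J(\Phi)$. ∎

## 7. Proofs of Theorems A and B

**Proof of Theorem B.** Choose a lifting $F$ of $\alpha$ that commutes with complements. Regard it also as a map from $E=2^\omega$ into the Boolean sheaf of $J$. Since $\alpha$ is a homomorphism, $x\cap a=y\cap a$ implies $F(x)=_{F(a)}F(y)$.

The family
$$\{a:F(a)\in\mathcal J(F)\}\tag{3}$$
is closed under subsets and finite unions, because $J\subseteq\mathcal J(F)$. It contains every finite $a$, because $x\cap a$ then takes only finitely many values. By Proposition 6.2 and (T2), it is a nonmeager ideal.

For $a$ in this ideal, apply Lemma 2.2 to $\Gamma_{F(a)}(F)\cap\big(\mathcal P(a)\times\mathcal P(F(a))\big)$. ∎

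**Proof of Theorem A.** Let $F$ and $F'$ be liftings of the isomorphism and of its inverse, both commuting with complements. For all $x,s,c$,
$$(F(x)\mathbin\triangle s)\cap c\in J\iff(x\mathbin\triangle F'(s))\cap F'(c)\in I.$$
Thus $c\in\mathcal J(F)$ if and only if $F'(c)\in\mathcal J(F')$. In other words, $\mathcal J(F)$ is the ideal (3) associated with the inverse isomorphism. So it is nonmeager, and it remains nonmeager in the Cohen extension.

Apply Corollary 5.2 to the constant maps with values in $\mathcal J(F)$. We obtain a Borel $g:\mathcal P(\mathbb N)\to\mathcal P(\mathbb N)$ such that $\forall^*y\ g(y)=_cF(y)$ for each $c\in\mathcal J(F)$.

Fix any $x\subseteq\mathbb N$. The map $y\mapsto x\mathbin\triangle y$ is a homeomorphism, and $F$ preserves symmetric differences modulo $J$. Therefore the analytic ideal
$$\{c:\forall^*y\quad g(y)\mathbin\triangle g(x\mathbin\triangle y)=_cF(x)\}$$
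includes $\mathcal J(F)$. By Lemma 2.1 it contains $\mathbb N$. Hence, for all $x$ and $s$,
$$s\mathbin\triangle F(x)\in J\iff\forall^*y\quad s\mathbin\triangle g(y)\mathbin\triangle g(x\mathbin\triangle y)\in J.$$
The right side is analytic in $(x,s)$. Lemma 2.2 now gives a continuous lifting. ∎

## 8. Reduced products

**Proposition 8.1** (PFA). *Let $S$ be an analytic sheaf. Suppose $\Phi:\omega^\omega\to S$ satisfies $\Phi(x)=_a\Phi(y)$ whenever $x\restriction a=y\restriction a$. Then there is a Borel $h$ with $h(x)=_{\mathbb N}\Phi(x)$ for all $x$.*

*Proof.* For $f\in\omega^\omega$ with $f\ge1$, let $E_f=\prod_n\{0,\dots,f(n)\}$ and $\mathcal J_f=\mathcal J(\Phi\restriction E_f)$. By Proposition 6.2 with $F$ the identity, $\mathcal J_f$ is nonmeager. For $a\in\mathcal J_f$ put
$$c_{f,a}(x)=\{n\in a:x(n)\le f(n)\}.$$
The relation $s=_{c_{f,a}(x)}\Phi(x)$ is analytic in $(x,s)$. Indeed, it holds exactly when some $t$ satisfies $t=_a\Phi(\min(x,f))$ and $s=_{c_{f,a}(x)}t$.

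If $x$ is Cohen generic, the sets $c_{f,a}(x)$ generate a nonmeager ideal. To see this, fix an interval partition in $V[x]$. Since $V\cap\omega^\omega$ is nonmeager, some $f\ge1$ in $V$ dominates $x$ on infinitely many of the intervals. Since $\mathcal J_f$ is still nonmeager, some $a\in\mathcal J_f$ includes infinitely many of those intervals. So (T2) applies.

Let $g$ be the Borel function given by Corollary 5.2. Fix any $x\in\omega^\omega$, and let $m_x(b,y)$ agree with $x$ on $b$ and with $y$ elsewhere. The map $m_x$ is continuous and sends nonempty open sets to sets with nonempty interior. So its preimages of comeager sets are comeager.

Take $f=x+1$. For $a\in\mathcal J_f$ we have $c_{f,a}(m_x(b,y))\supseteq a\cap b$, and also $\Phi(m_x(b,y))=_b\Phi(x)$. Hence the analytic ideal
$$\{a:\forall^*(b,y)\quad g(m_x(b,y))=_{a\cap b}\Phi(x)\}$$
includes $\mathcal J_f$, and so contains $\mathbb N$. It follows that
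$$s=_{\mathbb N}\Phi(x)\iff\forall^*(b,y)\quad g(m_x(b,y))=_bs.$$
For the implication from right to left, note that the ideal $\{b:s=_b\Phi(x)\}$ is then comeager.

Thus $\Gamma_{\mathbb N}(\Phi)$ is analytic. By Jankov–von Neumann uniformization there are a dense $G_\delta$ set $C$ and a continuous $h_0:C\to S$ with $h_0(x)=_{\mathbb N}\Phi(x)$ on $C$.

For each $x$, comeager many $(b,y)$ have both $m_x(b,y)$ and $m_x(\mathbb N\setminus b,y)$ in $C$. Choose such a pair as a Borel function of $x$, and set
$$h(x)=h_0(m_x(b,y))\,\big|_b\,h_0(m_x(\mathbb N\setminus b,y)).\qquad∎$$

For elements $x,y$ of a product of metric spaces, write $x=^I_ay$ if $\{n\in a:d(x_n,y_n)\ge\varepsilon\}\in I$ for every $\varepsilon>0$.

**Theorem 8.2** (PFA). *Let $I,J$ be analytic ideals, and let $M_n,L_n$ be nonempty complete separable metric spaces. Let $\alpha:\mathcal P(\mathbb N)/I\to\mathcal P(\mathbb N)/J$ be an isomorphism. Suppose $\Phi:\prod M_n\to\prod L_n$ satisfies*
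$$x=^I_ay\ \Longrightarrow\ \Phi(x)=^J_c\Phi(y)\qquad\text{whenever }\alpha([a])=[c].$$
*Then there is a Borel $h$ with $h(x)=^J_{\mathbb N}\Phi(x)$ for all $x$.*

*Proof.* If $\prod L_n$ is countable, then almost all $L_n$ are singletons and a constant $h$ works. Otherwise let $F$ be a continuous lifting of $\alpha$, given by Theorem A. Make $S=\prod L_n$ an analytic sheaf by letting $s=_at$ mean $s=^J_{F(a)}t$. The element $s|_at$ agrees with $s$ on $F(a)$ and with $t$ elsewhere.

Fix a dense sequence in each $M_n$. These sequences define a coordinatewise map $e:\omega^\omega\to\prod M_n$. Choose a Borel $\nu:\prod M_n\to\omega^\omega$ with $d(e(\nu(x))_n,x_n)<2^{-n}$ for all $x$ and $n$. Apply Proposition 8.1 to $\Phi\circ e$, and compose the resulting Borel map with $\nu$. ∎

**Proof of Theorem C.** By Stampfli's theorem [St], in a unital primitive C\*-algebra
$$\sup_{\|y\|\le1}\|xy-yx\|=2\operatorname{dist}(x,\mathbb C1).$$
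Hence every central element of $\prod A_n/\bigoplus_IA_n$ is represented by a sequence of scalars. Its central projections are therefore the classes $p_a$ of characteristic functions of sets $a\subseteq\mathbb N$, and they form a copy of $\mathcal P(\mathbb N)/I$. The same holds for the second quotient. So the given isomorphism restricts to an isomorphism $\alpha:\mathcal P(\mathbb N)/I\to\mathcal P(\mathbb N)/J$.

Choose any lifting $\Phi$ between the products of the unit balls. Since $x=^I_ay$ is equivalent to $p_a[x]=p_a[y]$, the map $\Phi$ satisfies the hypothesis of Theorem 8.2. That theorem gives a Borel lifting. ∎

## References

- [CS] B. Claverie, R. Schindler, *Woodin's axiom (∗), bounded forcing axioms, and precipitous ideals on $\omega_1$*, J. Symbolic Logic 77 (2012).
- [DFV] B. De Bondt, I. Farah, A. Vignati, *Trivial isomorphisms between reduced products*, arXiv:2307.06731.
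- [DV] B. De Bondt, A. Vignati, *A metric lifting theorem*, arXiv:2411.11127.
- [F1] I. Farah, *Analytic quotients*, Mem. Amer. Math. Soc. 148 (2000), no. 702.
- [F2] I. Farah, *Luzin gaps*, Trans. Amer. Math. Soc. 356 (2004).
- [F3] I. Farah, *Rigidity conjectures*, in Logic Colloquium 2000, Lecture Notes in Logic 19, 2005.
- [F4] I. Farah, *Biba's trick, with applications*, arXiv:2412.09716.
- [FGVV] I. Farah, S. Ghasemi, A. Vaccaro, A. Vignati, *Corona rigidity*, arXiv:2201.11618.
- [FS] I. Farah, S. Shelah, *Trivial automorphisms*, Israel J. Math. 201 (2014); arXiv:1112.3571.
- [G] S. Ghasemi, *Isomorphisms of quotients of FDD-algebras*, arXiv:1310.1353.
- [Gr] S. Grigorieff, *Combinatorics on ideals and forcing*, Ann. Math. Logic 3 (1971).
- [J] W. Just, *A weak version of AT from OCA*, in Set Theory of the Continuum, MSRI Publications 26, 1992.
- [K] A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
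- [KR1] V. Kanovei, M. Reeken, *New Radon–Nikodym ideals*, Mathematika 47 (2000).
- [KR2] V. Kanovei, M. Reeken, *On Ulam's problem of stability of non-exact homomorphisms*, Proc. Steklov Inst. Math. 231 (2000).
- [S] S. Shelah, *Proper Forcing*, Lecture Notes in Mathematics 940, Springer, 1982.
- [SS] S. Shelah, J. Steprāns, *PFA implies all automorphisms are trivial*, Proc. Amer. Math. Soc. 104 (1988).
- [St] J. G. Stampfli, *The norm of a derivation*, Pacific J. Math. 33 (1970).
- [Ta] M. Talagrand, *Compacts de fonctions mesurables et filtres non mesurables*, Studia Math. 67 (1980).
- [To] S. Todorcevic, *Partition Problems in Topology*, Contemporary Mathematics 84, 1989.
- [V] B. Veličković, *OCA and automorphisms of $\mathcal P(\omega)/\mathrm{fin}$*, Topology Appl. 49 (1993).
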